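\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nono-theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\GG}{\mathbf{\Gamma}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
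\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Monodromy of the trigonometric Casimir equations]{Monodromy of the trigonometric Casimir equations and degeneration of the dynamical difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any simple Lie algebra and any $\hbar\neq0$, we show that the solutions of the trigonometric Casimir equations with values in a finite dimensional Yangian module form a module over the quantum loop algebra, and that their monodromy is the quantum Weyl group action. This proves a conjecture of Toledano Laredo. We also extend Balagovi\'c's degeneration theorem to all coweights and to solutions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
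Let $\g$ be a complex simple Lie algebra. The quantum loop algebra $U_qL\g$ gives rise to the trigonometric dynamical difference equations \cite{EV}, and the Yangian $Y_\hbar\g$ to the trigonometric Casimir equations \cite{TL1}. Balagovi\'c \cite[Theorem 6]{Ba} proved that the first system degenerates to the second: for $\mu$ in the coroot lattice, the operator of shift by $\mu$ agrees with the Casimir operator in the direction $\mu$ to first order. This concerns the coefficients of the equations. Convergence of solutions is taken as an assumption in \cite[Remark 9]{Ba}, and the monodromy is mentioned there as an open problem.

We treat both questions, for every $\g$ and every finite dimensional module. The precise statements are Theorems \ref{main} and \ref{degen}.

\begin{nono-theorem}
Let $\hbar\in\CC^\times$, $q=e^{\pi\ii\hbar}$, and let $V$ be a finite dimensional $Y_\hbar\g$-module.
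\begin{enumerate}
\item The $V$-valued solutions of the trigonometric Casimir equations form a $U_qL\g$-module, where Lusztig's form is used if $q$ is a root of unity. The monodromy representation of the affine braid group is equivalent to the quantum Weyl group action on this module.
\item For $\hbar\notin\QQ$, every finite dimensional type $1$ module over $U_qL\g$ arises in this way.
\item The dynamical difference equations degenerate to the Casimir equations in the direction of every coweight. Up to an explicit abelian factor, every solution of the latter is a limit of solutions of the former.
\end{enumerate}
\end{nono-theorem}

The quantum Weyl group operators are, up to signs, the values at infinity of the dynamical Weyl group operators. So the link found in \cite{Ba} runs in both directions: the difference equations yield the differential equations by degeneration, and the differential equations return the algebra and the operators that define the difference equations.

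\subsection{The context}
The description of the monodromy by quantum Weyl group operators was conjectured in \cite{TL1}. Gautam and Toledano Laredo \cite{GTL2} proved it for $\fsl_2$, formal $\hbar$ and tensor products of evaluation modules, and stated that their method extends to such modules for $\fsl_n$. To our knowledge the other cases were open; see \cite[\S1.2]{Z2} for a recent account. Related results for Hilbert schemes and affine type $A$ quiver varieties are due to Smirnov \cite{Sm} and Zhu \cite{Z1}. The geometric counterpart for quiver varieties, due to Bezrukavnikov and Okounkov, is surveyed in \cite{Ok}. For the rational Casimir connection the analogous theorem is proved in \cite{TL2,ATL}. We do not use these results.

Our main input is the functor $\GG$ of \cite{GTL3}, an analytic version of the homomorphism of \cite{GTL1} used in \cite{Ba}. It is defined for irrational $\hbar$ and for non-congruent modules. Our construction agrees with $\GG$ on these and extends it to all cases. The action of the coroot lattice was computed in \cite{GTL2,GTL4}, and we recover it in another form.

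Several ideas come from elsewhere. Reducing the monodromy to rank one is Cherednik's method for the affine KZ equations \cite{Ch}. Quantum group generators which are horizontal for the rational Casimir connection and involve Gamma functions occur as Stokes data in \cite{TLX,Xu}; see also \cite{AG}. Convergence of solutions is an instance of confluence in the sense of Sauloy \cite{Sa}. The main new steps are Proposition \ref{rankone}, which computes the rank one connection matrix on every module by passing through $\fsl_3$, and Proposition \ref{entire}, which deals with roots of unity.

\subsection{The roadmap of the paper}
Section 2 contains notation. Sections 3 and 4 recall the two systems of equations and the results that we quote. Section 5 states the main theorem and deduces the degeneration theorem from it. Section 6 proves the main theorem.

\section{Preliminaries}
Let $\g$ have Cartan subalgebra $\h$, positive roots $\mathbf R_+$, simple roots $\alpha_1,\dots,\alpha_n$, highest root $\theta$, Weyl group $W$ and Chevalley generators $e_i,f_i,h_i$. These span subalgebras $\s_i\cong\fsl_2$. The invariant form satisfies $\langle\alpha_i,\alpha_j\rangle=d_ia_{ij}$, with $d_i$ coprime positive integers. Choose root vectors with $\langle x_\alpha^+,x_\alpha^-\rangle=1$ and put
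$$t_\alpha=[x^+_\alpha,x^-_\alpha],\qquad K_\alpha=x_\alpha^+x_\alpha^-+x_\alpha^-x_\alpha^+,\qquad K_i=K_{\alpha_i}=d_i(e_if_i+f_ie_i).$$
Let $Q^\vee\subset P^\vee\subset\h$ be the coroot and coweight lattices and $\omega_i^\vee$ the fundamental coweights. Put $\rho^\vee=\sum\omega_i^\vee$ and $\varrho=\sum d_i\omega_i^\vee$. Let $G$ be the simply connected group of $\g$, and $H$ its maximal torus.

The irreducible $\fsl_2$-module of highest weight $m$ is $L_m$, with basis $v_j=f^jv_0/j!$. The algebra $\widehat{U\fsl_2}=\prod_m\End L_m$ acts on every locally finite $\fsl_2$-module. It contains $\tilde s=\exp(e)\exp(-f)\exp(e)$, and $\tilde sv_j=(-1)^{m-j}v_{m-j}$.

\begin{lemma}\label{faithful}
A nonzero element of $U\fsl_2[u]$ acts nontrivially on some tensor product $\CC^2(a_1)\otimes\dots\otimes\CC^2(a_N)$ of evaluation modules.
\end{lemma}
\begin{proof}
Let $N$ be its PBW degree. The component of its image in $\fsl_2^{\otimes N}\subset(\CC\oplus\fsl_2)^{\otimes N}$, as a polynomial in the $a_p$, is $N!$ times its symbol.
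\end{proof}

We use the method of Frobenius in the following form. Consider $x\psi'=(R+\sum_{k\ge1}R_kx^k)\psi$ on a disc, where $\ad R$ has no positive integer eigenvalue. There is a unique fundamental solution $P(x)x^R$ with $P$ holomorphic and $P(0)=1$, given by
\begin{equation}\label{frob}
(k-\ad R)P_k=\sum_{l\ge1}R_lP_{k-l}.
\end{equation}
If the coefficients of any such system, resonant or not, are multiplied by $\epsilon$, then $P^{\pm1}$ are meromorphic in $\epsilon\in\CC$ and holomorphic near $\epsilon=0$.

\section{Quantum loop algebras and the dynamical difference equations}

\subsection{The algebra and its quantum Weyl group}\label{qweyl}
Over $\CC(q)$, the quantum loop algebra has Kac--Moody generators $\cE_i,\cF_i,\cK_i^{\pm1}$, $0\le i\le n$. It also has loop generators $E_{i,k},F_{i,k},\cK_i^{\pm1}$, $1\le i\le n$, $k\in\ZZ$. The commutators $[E_{i,k},F_{i,l}]$ determine the commuting currents $\cK_i(\zeta)$. Our conventions are those of \cite{GTL3,GTL4}, with $q_i=q^{d_i}$, $d_0=\langle\theta,\theta\rangle/2$ and $h_0=-\theta^\vee$. In particular
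\begin{equation}\label{EE}
E_{i,k+1}E_{i,l}-q_i^2E_{i,l}E_{i,k+1}=q_i^2E_{i,k}E_{i,l+1}-E_{i,l+1}E_{i,k}.
\end{equation}
For $q\in\CC^\times$, we denote by $U_qL\g$ the specialization of Lusztig's $\CC[q^{\pm1}]$-form, generated by $\cK_i^{\pm1}$ and the divided powers $\cE_i^{(r)},\cF_i^{(r)}$. This is the usual algebra unless $q$ is a root of unity. Modules are finite dimensional and of type $1$: they have a weight decomposition, and $\cK_i=q_i^{h_i}$.

Let $BW^{aff}\subset BW^{ext}=\Pi\ltimes BW^{aff}$ be the affine and extended affine braid groups. The first has Coxeter generators $s_0,\dots,s_n$. The second is generated by $s_1,\dots,s_n$ and commuting elements $t^\mu$, $\mu\in P^\vee$, and $t^\mu\in BW^{aff}$ for $\mu\in Q^\vee$.

The quantum Weyl group action $b\mapsto\mathbb S_b$ of $BW^{aff}$ on a module sends $s_i$ to Lusztig's operator $\mathbb S_i=T''_{i,1}$ \cite{Lu}. On each weight space this is a universal Laurent polynomial in $q_i$ and polynomial in the divided powers of $\cE_i,\cF_i$. For generic $q$ and a vector $v$ of weight $m$ for $h_i$ with $\cE_iv=0$,
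\begin{equation}\label{S}
\mathbb S_i\,\cF_i^{(j)}v=(-1)^{m-j}q_i^{(j+1)(m-j)}\cF_i^{(m-j)}v.
\end{equation}
The group $BW^{ext}$ acts on the algebra by automorphisms $T_b$. Here $T_{s_i}$ is conjugation by $\mathbb S_i$, and $\Pi$ permutes the Kac--Moody generators. Fix signs $o(i)=\pm1$ which alternate along the Dynkin diagram of $\g$. Beck's identification of the two presentations \cite{Be} satisfies $E_{i,0}=\cE_i$, $F_{i,0}=\cF_i$ and
\begin{equation}\label{beck}
T_{t^\mu}E_{j,k}=o(j)^{\alpha_j(\mu)}E_{j,k-\alpha_j(\mu)},\qquad T_{t^\mu}F_{j,k}=o(j)^{\alpha_j(\mu)}F_{j,k+\alpha_j(\mu)}.
\end{equation}

Specialize $q$ and the loop variable to $1$. Then $\cE_0,\cF_0$ become root vectors $e_0\in\g_{-\theta}$, $f_0\in\g_\theta$, and the quantum Weyl group becomes a homomorphism
$$\sigma:BW^{aff}\to N_G(H),\qquad\sigma(s_i)=\exp(e_i)\exp(-f_i)\exp(e_i).$$
The automorphisms $T_b$ specialize to inner automorphisms of $\g$, so $\sigma$ extends to $BW^{ext}$ modulo the centre $Z(G)$. By \eqref{beck}, $\sigma(t^\mu)$ lies in $H$ and multiplies $e_j$ by $o(j)^{\alpha_j(\mu)}$.

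\subsection{The difference equations}\label{diffeq}
Fix a step $\eta$ and put
\begin{equation}\label{B}
\mathbb B_i(y)=\sum_{k\ge0}\frac{(q_i-q_i^{-1})^kq_i^{k(k-1)/2}y^k}{[k]_{q_i}!}\,\cF_i^k\cE_i^k\prod_{r=1}^k(1-q_i^{2r}\cK_iy)^{-1}.
\end{equation}
For dominant $\mu\in P^\vee$ take a reduced expression $t^\mu=\pi s_{i_1}\cdots s_{i_l}$. The affine roots $s_{i_l}\cdots s_{i_{j+1}}\alpha_{i_j}=\beta_j+k_j\delta$ run once through all $\alpha+k\delta$ with $\alpha\in\mathbf R_+$ and $0\le k<\alpha(\mu)$. For $\lambda\in\h$ set
$$\mathbb B^\mu(\lambda)=\prod_{j=1}^lT_{s_{i_l}}^{-1}\cdots T_{s_{i_{j+1}}}^{-1}\Big(\mathbb B_{i_j}\big(e^{-\beta_j(\lambda)-k_j\eta}\big)\Big),$$
with $j$ increasing from left to right. By \cite{EV} this does not depend on the reduced expression. For $\mu\in Q^\vee$ put $\cL^\mu=\sigma(t^\mu)^{-1}\mathbb S_{t^\mu}$. On the modules considered below these operators are close to $1$, and we extend them to $P^\vee$ by taking principal roots. The trigonometric dynamical difference equations are
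\begin{equation}\label{DD}
f(\lambda+\eta\mu)=\cA^\mu(\lambda)f(\lambda),\qquad\cA^\mu(\lambda)=\cL^\mu\,\mathbb B^\mu(\lambda).
\end{equation}
For $\mu$ which is not dominant, $\cA^\mu$ is defined by the compatibility condition
\begin{equation}\label{cocycle}
\cA^{\mu+\nu}(\lambda)=\cA^\mu(\lambda+\eta\nu)\cA^\nu(\lambda).
\end{equation}

The dynamical variable $\lambda'$ and the step $\kappa$ of \cite{EV,Ba} are related to ours by $q^{2\lambda'}=e^{-\lambda}$ and $q^{2\kappa}=e^{-\eta}$. Their evaluation parameters are part of our module. For $\mu\in Q^\vee$ the factorization \eqref{DD} is that of \cite[\S\S6.2, 6.5]{Ba}. For other coweights, the operator of \cite{EV} in front of $\mathbb B^\mu$ implements \eqref{beck} without the signs. So does $\cL^\mu$, by Theorem \ref{degen}, and on an irreducible module the two therefore agree up to a scalar.

\section{Yangians and the trigonometric Casimir equations}

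\subsection{The Yangian}\label{yangian}
The algebra $Y_\hbar\g$ has generators $\xi_{i,r},x_{i,r}^\pm$, $r\ge0$. The $\xi_{i,r}$ commute, and
\begin{gather*}
[\xi_{i,0},x^\pm_{j,s}]=\pm d_ia_{ij}x^\pm_{j,s},\qquad[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\xi_{i,r+s},\\
[y_{i,r+1},x^\pm_{j,s}]-[y_{i,r},x^\pm_{j,s+1}]=\pm\tfrac\hbar2d_ia_{ij}(y_{i,r}x^\pm_{j,s}+x^\pm_{j,s}y_{i,r})\qquad(y=\xi\text{ or }x^\pm),
\end{gather*}
together with the Serre relations. With $\deg\hbar=1$ and generators of degree $r$ it is graded. It is free over $\CC[\hbar]$, and modulo $\hbar$ it is $U\g[u]$ \cite{Le}. The generators with index $i$, rescaled to $\xi_{i,r}/d_i$ and $x^\pm_{i,r}/\sqrt{d_i}$, generate a subalgebra $Y^{(i)}\cong Y_{d_i\hbar}\fsl_2$. In rank one we write $\xi_r,e_r,f_r$ for the generators, and $h,e,f$ for those of degree $0$.

Put $\xi_i(u)=1+\hbar\sum\xi_{i,r}u^{-r-1}$ and $x_i^\pm(u)=\sum x^\pm_{i,r}u^{-r-1}$. Define a linear map $A:\h\to Y_\hbar\g$ by $A(d_ih_i)=\xi_{i,1}-\frac\hbar2\xi_{i,0}^2$. Then $[A(\mu),x^\pm_{j,r}]=\pm\alpha_j(\mu)x^\pm_{j,r+1}$. So the shift $\sS:x^\pm_{j,r}\mapsto x^\pm_{j,r+1}$ is $\pm\ad A(\omega_j^\vee)$, and it commutes with left and right multiplication by the $\xi_{i,r}$. The defining relations give
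\begin{equation}\label{xix}
(u-\sS\mp b)\,\xi_i(u)x^\pm_{j,0}=(u-\sS\pm b)\,x^\pm_{j,0}\,\xi_i(u),\qquad b=\hbar d_ia_{ij}/2.
\end{equation}

Let $V$ be a finite dimensional module, with $\hbar\in\CC^\times$. The series $\xi_i(u)$ and $x_i^\pm(u)$ act on $V$ by rational functions \cite{GTL3}. These have a common set of poles $\Sigma_i$, because $[x_i^\pm(u),x^\mp_{i,0}]=\pm(\xi_i(u)-1)/\hbar$ and $\ad x^\mp_{i,0}$ is injective on operators of weight $\pm\alpha_i$. Let $V_\chi$ be the joint generalized eigenspace of the $\xi_i(u)$ with eigenvalues $\chi=(\chi_i(u))$. By \eqref{xix}, if $x_j^\pm(u)$ has a nonzero component $V_\chi\to V_{\chi'}$, then this component has a single pole $c\in\Sigma_j$, and
\begin{equation}\label{lweights}
\frac{\chi_i'(u)}{\chi_i(u)}=\Big(\frac{u-c+\hbar d_ia_{ij}/2}{u-c-\hbar d_ia_{ij}/2}\Big)^{\pm1}\quad\text{for all }i.
\end{equation}

Multiplying the generators of degree $r$ by $\epsilon^r$ turns $V$ into a $Y_{\epsilon\hbar}\g$-module $V_\epsilon$. We say that a statement holds \emph{for small modules} if, for every $V$, it holds for $V_\epsilon$ whenever $|\epsilon|$ is small enough.

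We need two standard facts in type $A$; see \cite[Ch.~12]{CP} and \cite[\S3.1]{Mo}.
\begin{itemize}
\item $Y_\hbar\fsl_p$ acts on $\CC^p(a_1)\otimes\dots\otimes\CC^p(a_N)$. Elements of degree $d$ act by homogeneous polynomials of degree $d$ in $(\hbar,a)$, and at $\hbar=0$ this is the tensor product of evaluation modules for $\fsl_p[u]$. For $p=2$ the eigenvalues of $\xi(u)$ are $\prod_k(1\pm\hbar/(u-a_k))$.
\item There is an evaluation homomorphism $Y_\hbar\fsl_3\to U\mathfrak{gl}_3$ which is the identity on $\fsl_3$ and maps $Y^{(1)}$ into $U\mathfrak{gl}_2$.
\end{itemize}

\subsection{The functor $\GG$}
The module $V$ is \emph{non-congruent} if no two points of any $\Sigma_i$ differ by a nonzero integer. Small modules have this property. For $\g=\fsl_2$ and such a $V$, put
\begin{equation}\label{Gamma}
\begin{gathered}
g^\pm(u)=\lim_{N\to\infty}N^{\mp\hbar h}\prod_{k=1}^N\xi(u\pm k),\qquad\cK(e^{2\pi\ii u})=g^+(u)\xi(u)g^-(u),\\
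E_k=\Gamma(1+\hbar)\oint e^{2\pi\ii ku}g^+(u)e(u)\frac{du}{2\pi\ii},\qquad F_k=\Gamma(1+\hbar)\oint e^{2\pi\ii ku}g^-(u)f(u)\frac{du}{2\pi\ii}.
\end{gathered}
\end{equation}
The contour consists of small circles around the poles of $e(u)$ and $f(u)$. For general $\g$, apply these formulas to each $Y^{(i)}$.

\begin{theorem}[\cite{GTL3}]\label{GTL}
For $\hbar\notin\QQ$ and $q=e^{\pi\ii\hbar}$, formulas \eqref{Gamma} define a $U_qL\g$-module $\GG(V)$ on every non-congruent $V$. Every finite dimensional type $1$ module is of this form.
\end{theorem}

For any $V$, the operators \eqref{Gamma} on $V_\epsilon$ are holomorphic in $\epsilon$ outside a discrete subset of $\CC^\times$. So the relations also hold for small modules when $\hbar\in\QQ$.

\subsection{The Casimir equations and their monodromy}\label{casimir}
On $\h^{reg}=\{\lambda:\alpha(\lambda)\notin2\pi\ii\ZZ\text{ for all roots }\alpha\}$ consider
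\begin{equation}\label{Cas}
\partial_\mu\psi=\Omega_\lambda(\mu)\psi,\qquad\Omega_\lambda(\mu)=A(\mu)-\frac\hbar2\sum_{\alpha\in\mathbf R_+}\frac{\alpha(\mu)}{e^{\alpha(\lambda)}-1}K_\alpha.
\end{equation}
This connection is flat and $W$-equivariant \cite{TL1}. In the notation of \cite[Theorem 1]{Ba} it has $b=-2$. Passing from $V$ to $V_\epsilon$ multiplies $\Omega$ by $\epsilon$, so no generality is lost by fixing $b$.

Let $\Sol(V)$ be the space of $V$-valued solutions on the convex set $\mathcal D=\{\re\alpha_i(\lambda)>0,\ 1\le i\le n\}$. The torus $H$ acts on it. Put $z_i=e^{-\alpha_i(\lambda)}$. A small module has a \emph{canonical solution}
$$\Psi(\lambda)=\sH(z)\,e^{A(\lambda)},\qquad\sH\text{ holomorphic for }|z_i|<1,\quad\sH(0)=1.$$

Let $t^\mu$ act on $\h$ by translation by $2\pi\ii\mu$. Then $BW^{aff}$ is the fundamental group of $\h^{reg}/(W\ltimes Q^\vee)$, and $BW^{ext}$ is the orbifold fundamental group of $\h^{reg}/(W\ltimes P^\vee)$ \cite{vdL}. Since $W$ does not act on $V$, the monodromy requires a lift to $N_G(H)$, as in \cite{TL1}. We use $\sigma$. Thus the monodromy representation $b\mapsto M_b$ of $BW^{aff}$ on $\Sol(V)$ is determined by
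\begin{equation}\label{M}
(M_{s_i}\psi)(\lambda)=\sigma(s_i)\psi(s_i\lambda)\quad(i\ge1),\qquad(M_{t^\mu}\psi)(\lambda)=\sigma(t^\mu)\psi(\lambda-2\pi\ii\mu).
\end{equation}
In the first formula $\psi$ is continued across the wall $\alpha_i=0$ along the half turn $\alpha_i\mapsto e^{-\pi\ii}\alpha_i$. The same formulas define an action of $BW^{ext}$ modulo $Z(G)$.

\section{The main theorem}

\subsection{Statement}

\begin{theorem}\label{main}
Let $\hbar\in\CC^\times$, $q=e^{\pi\ii\hbar}$, and let $V$ be any finite dimensional $Y_\hbar\g$-module.
\begin{enumerate}
\item $\Sol(V)$ has a $U_qL\g$-module structure, functorial in $V$, whose weight spaces are those of $H$. It is given by \eqref{action} below.
\item On this module, $\mathbb S_b=q^{-\varrho/2}M_b\,q^{\varrho/2}$ for all $b\in BW^{aff}$.
\item For small modules, $v\mapsto\Psi v$ is an isomorphism $\GG(V)\to\Sol(V)$.
\item If $\hbar\notin\QQ$ and $V$ is non-congruent, then $\Sol(V)\cong\GG(V)$.
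\end{enumerate}
\end{theorem}

Combining this with Theorem \ref{GTL} gives the conjecture of \cite{TL1}.

\begin{corollary}
For $\hbar\notin\QQ$ and $V$ non-congruent, the monodromy of the trigonometric Casimir equations on $V$ is equivalent to the quantum Weyl group action on $\GG(V)$. The quantum Weyl group action on every finite dimensional type $1$ module is such a monodromy.
\end{corollary}

\begin{remark}
The version of the conjecture over formal power series follows, for every $V$, by expanding (2) and (3) for $V_\epsilon$ at $\epsilon=0$. When $V$ is congruent or $\hbar$ is rational, $\GG(V)$ is not defined in general, and we do not identify $\Sol(V)$ with a module constructed by other means.
\end{remark}

\subsection{Degeneration of the difference equations and of their solutions}
For small $\eta$ let $\cA^\mu_\eta$ be the operators \eqref{DD} with step $\eta$ on $\GG(V_\epsilon)$, where $2\pi\ii\epsilon=-\eta$. Thus $q=e^{-\eta\hbar/2}$, and $\kappa=1/\hbar$ in the notation of \cite{Ba}. Put
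$$D_\mu(\lambda)=A(\mu)-\hbar\sum_{\alpha\in\mathbf R_+}\frac{\alpha(\mu)}{e^{\alpha(\lambda)}-1}x_\alpha^-x_\alpha^+,\qquad\Delta(\lambda)=\prod_{\alpha\in\mathbf R_+}(1-e^{-\alpha(\lambda)})^{\hbar t_\alpha/2}.$$
Since $K_\alpha=2x^-_\alpha x^+_\alpha+t_\alpha$, a function $\psi$ solves \eqref{Cas} if and only if $g=\Delta\psi$ solves $\partial_\mu g=D_\mu g$. Both $\Delta$ and the elements of $\Sol(V)$ extend to
$$\mathcal D'=\{\lambda:\alpha(\lambda)\notin2\pi\ii\ZZ+\mathbb R_{\le0}\text{ for all }\alpha\in\mathbf R_+\},$$
which is contracted into $\mathcal D$ by the flow in the direction $\rho^\vee$.

\begin{theorem}\label{degen}
Let $V$ be any finite dimensional $Y_\hbar\g$-module.
\begin{enumerate}
\item For all dominant $\mu\in P^\vee$ we have the exact formula $\cA^\mu_\eta(\lambda)=e^{\eta A(\mu)}\,\mathbb B^\mu(\lambda)$.
\item For all $\mu\in P^\vee$, the operator $\cA^\mu_\eta(\lambda)$ is holomorphic at $\eta=0$, and $\cA^\mu_\eta=1+\eta D_\mu+O(\eta^2)$ locally uniformly on $\h^{reg}$.
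\item For every $\psi\in\Sol(V)$ there are meromorphic solutions $f_\eta$ of \eqref{DD} such that $f_\eta\to\Delta\psi$ as $\eta\to0^+$, uniformly on compact subsets of $\mathcal D'$.
\end{enumerate}
\end{theorem}

For $\mu\in Q^\vee$, the expansion in (2) is the main theorem of \cite{Ba}, and (1) is a form of the lattice formula of \cite{GTL4}.

\begin{proof}
(1) By Theorem \ref{main}(2),(3) and \eqref{M}, we have $\cL^\mu=e^{-2\pi\ii\epsilon A(\mu)}=e^{\eta A(\mu)}$ for $\mu\in Q^\vee$. The same then holds for $\mu\in P^\vee$. By \eqref{Gamma}, conjugation by $\cL^\nu$ is \eqref{beck} without the signs, so it agrees with $T_{t^\nu}$ on elements of weight zero. Concatenating reduced expressions now confirms \eqref{cocycle} for dominant $\mu,\nu$.

(2) At $\eta=0$ the operators $\cE_i,\cF_i,\mathbb S_i$ are holomorphic, with values $e_i,f_i,\sigma(s_i)$. By \eqref{B}, the factor of $\mathbb B^\mu$ for the root $\alpha+k\delta$ is
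$$1-\eta\hbar\,(e^{\alpha(\lambda)}-1)^{-1}x_\alpha^-x_\alpha^++O(\eta^2).$$
There are $\alpha(\mu)$ such factors for each $\alpha$. This proves (2) for dominant $\mu$, and \eqref{cocycle} gives the general case.

(3) The coefficients are holomorphic functions of $z$ near $0$. By \eqref{cocycle}, the operators
$$(\mathsf D_\eta^\mu p)(\lambda)=\cA_\eta^\mu(\lambda)^{-1}p(\lambda+\eta\mu)$$
define an action of $P^\vee$ on $V[[z_1,\dots,z_n]]$. Put $A=A(\rho^\vee)$, $\mathsf d_\eta=(\mathsf D_\eta^{\rho^\vee}-1)/\eta$ and $\mathsf d_0=\partial_{\rho^\vee}-D_{\rho^\vee}$. The operator $\mathsf d_\eta$ is triangular for the degree in $z$. Its diagonal block in degree $m$ is $(e^{-\eta(A+m)}-1)/\eta$, or $-(A+m)$ if $\eta=0$. Its part raising the degree by $k$ has norm at most $C^k$, uniformly in small $\eta\ge0$.

Let $c$ be an eigenvalue of $A$, with generalized eigenspace $V^c$. Take a small circle around $-c$. For $w$ on the circle, the diagonal blocks of $w-\mathsf d_\eta$ have inverses bounded uniformly in $m$ and in small $\eta\ge0$. For large $m$ this holds on the whole disc, because $\|e^{-\eta(A+m)}\|\le e^{-\eta K}$ with $K$ as large as we like. For the other $m$ it holds by continuity. Hence $(w-\mathsf d_\eta)^{-1}$ takes polynomials to series which converge on a fixed polydisc and depend continuously on $\eta\ge0$.

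Let $\Pi_\eta$ be the Riesz projector for this circle. Its image $J_\eta$ is finite dimensional, with a basis formed by the $\Pi_\eta(vz^\beta)$, where $v$ runs through a basis of $V^{c-|\beta|}$. The space $J_\eta$ is preserved by all $\mathsf D^\mu_\eta$. By (2), on $J_\eta$ we can write $\mathsf D^\mu_\eta=\exp(\eta\ell_\eta(\mu))$. Here $\ell_\eta:\h\to\End J_\eta$ is linear, has commuting values, is continuous in $\eta\ge0$, and $\ell_0(\mu)=\partial_\mu-D_\mu$. For $v\in V^c$ put
$$f_{\eta,v}(\lambda)=\big(e^{-\ell_\eta(\lambda)}\Pi_\eta v\big)(z).$$
For $\eta>0$ this solves \eqref{DD}. It converges to $f_{0,v}$ locally uniformly where $z$ is small, and $f_{0,v}$ solves $\partial_\mu g=D_\mu g$. As $s\to+\infty$ we have $f_{0,v}(s\rho^\vee)=e^{sA}v+O(e^{s(\re c-1/2)})$. So the $f_{0,v}$, for all $c$, span the space of solutions.

Finally, the equation in the direction $\rho^\vee$ extends $f_{\eta,v}$ meromorphically to $\h$. By (2), this extension is an Euler scheme along the rays $\lambda+\mathbb R_{\ge0}\rho^\vee$. It therefore converges uniformly on compact subsets of $\mathcal D'$.
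\end{proof}

\section{Proof of the main theorem}

\subsection{Operators attached to a wall}\label{walls}
Suppose that $V$ is small or that $\hbar\notin\QQ$. Then $\frac\hbar2\ad K_i$ has no nonzero integer eigenvalue. Fix $i\geq1$ and write $\lambda=xh_i/2+v$, where $\alpha_i(v)=0$ and $\re\alpha_j(v)>0$ for $j\ne i$. The equation in $x$ has a simple pole at $x=0$ with residue $-\hbar K_i/2$. Let $P(x,v)$ be its Frobenius series.

\begin{lemma}\label{wall}
Near $x=0$, the elements of $\Sol(V)$ are the functions $\psi=P(x,v)x^{-\hbar K_i/2}\phi(v)$, where $\partial_\mu\phi=\Omega_v(\mu)\phi$ for all $\mu\in\ker\alpha_i$. The operators $\Omega_v(\mu)$ commute with $\s_i$.
\end{lemma}
\begin{proof}
After the gauge transformation $P$, flatness says that the component $\Omega'(\mu)$ of the connection along $\mu\in\ker\alpha_i$ satisfies $x\partial_x\Omega'(\mu)=-\frac\hbar2[K_i,\Omega'(\mu)]$. It is holomorphic in $x$, so it is independent of $x$ and equals $\Omega_v(\mu)$.

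For the second claim, $A(\mu)$ commutes with $Y^{(i)}$, and $K_i$ does not occur in $\Omega_v(\mu)$. The coefficient of $K_\alpha$ is constant along each $\alpha_i$-string of positive roots. The sum of the $K_\alpha$ over a string is the symmetrized canonical element of the dual $\s_i$-modules $\bigoplus\g_\alpha$ and $\bigoplus\g_{-\alpha}$. So it commutes with $\s_i$.
\end{proof}

We obtain an algebra homomorphism
$$\ww_i:\widehat{U\s_i}\to\End\Sol(V),\qquad\ww_i(\gamma)\psi=P(x,v)\,x^{-\hbar K_i/2}\gamma\,\phi(v).$$
Equivariance and uniqueness of $P$ give $\tilde s_iP(-x,v)\tilde s_i^{-1}=P(x,v)$. Hence
\begin{equation}\label{Mi}
M_{s_i}=\ww_i\big(\tilde s_i\,e^{\pi\ii\hbar K_i/2}\big)=\ww_i\big(\tilde s_i\,q_i^{e_if_i}\big)\,q_i^{-h_i/2}.
\end{equation}

\begin{lemma}\label{indep}
For small modules, the space $\Sol(V)$ with its weight decomposition and the homomorphisms $\ww_1,\dots,\ww_n$ depends, up to isomorphism, only on $\hbar$ and the $\g$-module underlying $V$.
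\end{lemma}
\begin{proof}
We compare with the rational Casimir connection $\Omega^{rat}=-\frac\hbar2\sum K_\alpha\,d\alpha/\alpha$, for which the $\ww_i$ are defined in the same way. Put $R=-\frac\hbar2\sum K_\alpha$. Near $\lambda=0$ we have $\Omega_\lambda(\lambda)=R+\sum_{l\ge1}R_l(\lambda)$, with $R_l$ a homogeneous polynomial of degree $l$. Recursion \eqref{frob} gives a holomorphic function $g(\lambda)$ of weight zero, with $g(0)=1$, which transforms $\Omega$ into a flat form $\Omega'$ with $\Omega'_\lambda(\lambda)=R$. By flatness the homogeneous components of $\Omega'$ satisfy $(k-\ad R)\Omega'_k=0$. So $\Omega'=\Omega'_0=\Omega^{rat}$.

On the wall $\alpha_i=0$, the $R_l$ and $R+\hbar K_i/2$ commute with $\s_i$, as in Lemma \ref{wall}. Thus $\ad R$ preserves the commutant of $\s_i$, and by \eqref{frob} the restriction of $g$ to the wall lies in this commutant. Multiplication by $g$ replaces $\phi(v)$ by $g(v)\phi(v)$. So it intertwines the two homomorphisms $\ww_i$, for every $i$.
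\end{proof}

For a small $Y_\hbar\fsl_2$-module, define the \emph{connection matrix} $C$ by $\Psi=P(x)x^{-\hbar K/2}C$, where $K=ef+fe$. In general let $C_i$ be the connection matrix of $V$ as a $Y^{(i)}$-module. Put $v_0^{(i)}=\sum_{j\ne i}\omega_j^\vee$.

\begin{lemma}\label{frame}
For small modules, $\ww_i(\gamma)\Psi=\Psi\,C_i^{-1}\gamma C_i$.
\end{lemma}
\begin{proof}
Take $v=sv_0^{(i)}$, and put $y=e^{-s}$ and $A'=A(v_0^{(i)})$. The function $P$ is holomorphic near $x=y=0$. At $y=0$, both $P$ and $\sH$ become their rank one counterparts for $Y^{(i)}$, because $A(\omega_i^\vee-h_i/2)$ commutes with $Y^{(i)}$. Writing $\Psi=Px^{-\hbar K_i/2}\phi(s)$, we get $\phi(s)e^{-sA'}=C_i+O(y)$.

The matrix $J=\phi^{-1}\gamma\phi$ is constant by Lemma \ref{wall}, and $\ww_i(\gamma)\Psi=\Psi J$. Since $A'$ commutes with $Y^{(i)}$,
$$e^{sA'}(J-C_i^{-1}\gamma C_i)e^{-sA'}=O(e^{-s})\qquad(s\to+\infty).$$
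As $A'$ is small, this forces $J=C_i^{-1}\gamma C_i$.
\end{proof}

\subsection{The elements $\ee$ and $\ff$}
Define $\ee,\ff\in\widehat{U\fsl_2}$ by their action on $L_m$. We set $\ee v_0=\ff v_m=0$ and, for $1\le j\le m$,
$$\ee v_j=c_{m,j}(\hbar)\,ev_j,\qquad\ff v_{j-1}=c_{m,j}(-\hbar)\,fv_{j-1},\qquad c_{m,j}(\hbar)=\frac{\Gamma(1+\hbar)\Gamma(1-\hbar)}{\Gamma(1-j\hbar)\,\Gamma(1+(m+1-j)\hbar)}.$$
We write $\ee_i,\ff_i\in\widehat{U\s_i}$ for these elements with $\hbar$ replaced by $d_i\hbar$. In rank one, $E=E_0$ and $F=F_0$ denote the operators \eqref{Gamma}, and $A=A(h/2)$.

\begin{lemma}\label{ef}
\begin{enumerate}
\item For $\hbar\notin\QQ$, the elements $\ee,\ff,q^h$ satisfy the relations of $U_q\fsl_2$. Their quantum Weyl group operator is $\tilde s\,q^{ef}$.
\item If a small $Y_\hbar\fsl_2$-module is irreducible over $\fsl_2$, then $C=1$, $E=\ee$ and $F=\ff$.
\end{enumerate}
\end{lemma}
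\begin{proof}
(1) The reflection formula gives $c_{m,j}(\hbar)c_{m,j}(-\hbar)=[j]_q[m+1-j]_q/(j(m+1-j))$, which implies the relations. It also gives
$$\ff^{(j)}v_0=\frac{\gamma_j\gamma_{m-j}}{\gamma_m}\,v_j,\qquad\gamma_j=\prod_{k=1}^j\Gamma(1-k\hbar).$$
This coefficient is symmetric under $j\mapsto m-j$. Now compare \eqref{S} with $efv_j=(j+1)(m-j)v_j$.

(2) Weight spaces are one dimensional, so $A$ commutes with $K$. Hence $\Psi=(1-e^{-x})^{-\hbar K/2}e^{xA}$ and $C=1$. Also $e_rv_j=u_j^r\,ev_j$ and $f_rv_{j-1}=u_j^r\,fv_{j-1}$ for some scalars $u_j$. The relation $[e_1,e_0]=\hbar e_0^2$ gives $u_j=u_0-j\hbar$. We use this formula for $0\le j\le m+1$. From $\xi_r=[e_r,f]$ we get
$$\xi(u)v_j=\frac{(u-u_0)(u-u_{m+1})}{(u-u_j)(u-u_{j+1})}\,v_j.$$
Substitute this in \eqref{Gamma} and use $\prod_{k=1}^N(1+a/k)\sim N^a/\Gamma(1+a)$.
\end{proof}

\subsection{Extremal weight spaces}

\begin{lemma}\label{extremal}
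Let $V$ be a small $Y_\hbar\fsl_2$-module with $V[m+2]=0$, $m\ge0$. Then $C^{-1}\ee C=E$ on $V[m-2]$, and $C^{-1}\ff C=F$ on $V[m]$.
\end{lemma}
\begin{proof}
With $z=e^{-x}$, equation \eqref{Cas} reads
$$z\partial_z\psi=\Big(-A+\frac{\hbar z}{1-z}\big(fe+\tfrac h2\big)\Big)\psi.$$
On $V[m]$ the operator $K$ is scalar, so $C=1$ there. On $V[m-2]$ write $(1-z)^{-1+\hbar h/2}\sH(z)=\sum G_kz^k=G(z)$. Then $G_0=1$ and
$$(k+\ad A)(G_k-G_{k-1})=\hbar fe\,G_{k-1}.$$
Multiply on the left by $e_r$, and use $[A,e_r]=e_{r+1}$ and the identity $e_rf=\xi_r$ on $V[m]$. For $X_r=e_r(G_k-G_{k-1})$ we obtain
$$(k+\ad A)X_r-X_{r+1}=\hbar\xi_r\,eG_{k-1}.$$
Apply $(k+\ad A)^{-r-1}$ and sum over $r\ge0$. The sum converges because $V$ is small, and it telescopes to $eG_k=\xi(k+\ad A)\,eG_{k-1}$. Therefore
$$eG_k=\xi(k+\sS)\cdots\xi(1+\sS)\,e=k^{\hbar m}\big(g^+(\sS)e+o(1)\big).$$
By \eqref{Gamma}, $E=\Gamma(1+\hbar)g^+(\sS)e$. The Abelian theorem for power series now gives
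$$\lim_{z\to1^-}(1-z)^{1+\hbar m}\,eG(z)=\frac{\Gamma(1+\hbar m)}{\Gamma(1+\hbar)}\,E.$$
On the other hand $efe=me$ on $V[m-2]$, so $\Psi=Px^{-\hbar K/2}C$ shows that the same limit is $eC$. On $V[m-2]$ we have $\ee=c_{m,1}(\hbar)e=\frac{\Gamma(1+\hbar)}{\Gamma(1+\hbar m)}e$. Thus $\ee C=E$, which is the first claim.

For the second claim, let $\xi_r,e_r,f_r$ act on the dual space by $(-1)^r$ times the transposes of $\xi_r,f_r,e_r$. This is a module $V'$ over $Y_{-\hbar}\fsl_2$, and its Casimir equation is dual to that of $V$. So $C'=(C^{-1})^t$. The definitions give $(\ee')^t=\ff$ and $(E')^t=\Gamma(1-\hbar)\,f\,g^-(\sS)$. By \eqref{xix},
$$(k-\hbar)\,\xi(\sS-k)f=(k+\hbar)\,f\,\xi(\sS-k).$$
Taking the regularized product over $k\geq1$ yields $\Gamma(1+\hbar)g^-(\sS)f=\Gamma(1-\hbar)fg^-(\sS)$. Hence $(E')^t=F$, and the second claim is the transpose of the first claim for $V'$.
\end{proof}

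\subsection{The connection matrix in rank one}

\begin{proposition}\label{rankone}
On every small $Y_\hbar\fsl_2$-module, $C^{-1}\ee C=E$ and $C^{-1}\ff C=F$.
\end{proposition}
\begin{proof}
Put $D=C^{-1}\ee C-E$. We first note that on $V_\epsilon$ it has an expansion $\sum_d\epsilon^dD_d$, where $D_d\in Y_\hbar\fsl_2$ is homogeneous of degree $d$ and independent of $V$. For $E$ this follows by expanding \eqref{Gamma}. The matrix $C$ is the Drinfeld associator, a universal power series in $A$ and $\hbar K$. Finally, $c_{m,j}(\hbar)$ is symmetric in $-j\hbar$ and $(m+1-j)\hbar$. It is thus a power series in $\hbar$, $\hbar(h+1)$ and $\hbar^2fe$, evaluated on $v_j$.

\emph{Step 1: a commutation relation for $\fsl_3$.}
Let $\VV=(\CC^3)^{\otimes N}$. Let $\VV(k,l,m)$ be the weight space in which the three basis vectors of $\CC^3$ occur $k$, $l$ and $m$ times. For a small $Y_\hbar\fsl_3$-module structure on the $\fsl_3$-module $\VV$, put $\mathsf E=C_1^{-1}\ee_1C_1$ and $\mathsf F=C_2^{-1}\ff_2C_2$.

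Apply Lemma \ref{extremal} to the $Y^{(2)}$-module $\bigoplus_{l+m=N-k}\VV(k,l,m)$. It shows that $\mathsf F=F_{2,0}$ on every $\VV(k,l,0)$. By Theorem \ref{GTL}, $[E_{1,0},F_{2,0}]=0$. Hence, with $D$ computed in $Y^{(1)}$,
\begin{equation}\label{comm}
[\mathsf E,\mathsf F]=[D,F_{2,0}]\quad\text{on }\VV(k,l,0).
\end{equation}

First let the Yangian act through the evaluation homomorphism. Then $\VV$ is a sum of $Y^{(1)}$-submodules which are irreducible over $\s_1$. So $D=0$ by Lemma \ref{ef}(2), and both sides of \eqref{comm} vanish. By Lemmas \ref{indep} and \ref{frame}, the vanishing of $[\mathsf E,\mathsf F]$ on a weight space depends only on the underlying $\fsl_3$-module. It therefore also holds for $\CC^3(a_1)\otimes\dots\otimes\CC^3(a_N)$. For these modules we conclude that
\begin{equation}\label{two}
[D,F_{2,0}]=0\ \text{ on }\VV(k,l,0),\qquad D=0\ \text{ on }\VV(N-1,1,0).
\end{equation}
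The second identity is Lemma \ref{extremal} for $Y^{(1)}$.

\emph{Step 2: induction in the classical limit.}
Suppose that $D_d$ is the first nonzero term of the expansion. Write $D_d=\hbar^sD'$, where $D'$ has nonzero image $\bar D$ in $U\fsl_2[u]$. In \eqref{two} take the coefficient of $\epsilon^d$, divide by $\hbar^s$ and let $\hbar\to0$. Then \eqref{two} holds with $\bar D$ and $f_2$ in place of $D$ and $F_{2,0}$, on all tensor products of evaluation modules $\CC^3(a_p)$ for $\fsl_3[u]$.

We show by induction on $l$ that $\bar D=0$ on $\VV(k,l,0)$, for all $k$ and all $a_p$. The case $l=0$ holds because $\bar D$ has weight $\alpha_1$, and the case $l=1$ is in \eqref{two}. Let $l\ge2$ and $w\in\VV(k,l,0)$. Decompose $\VV(k,l-1,1)$ according to the position of the third basis vector. This is compatible with $\s_1[u]$, and each summand is a space $\VV(k,l-1,0)$ for $N-1$ points. By induction $\bar D$ kills $\VV(k,l-1,1)$, so
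$$f_2\bar Dw=\bar Df_2w=0.$$
The space $\VV(k+1,l-1,0)$ has weight $l-1>0$ for $h_2$, so $f_2$ is injective on it. Hence $\bar Dw=0$.

Thus $\bar D$ vanishes on all $\CC^2(a_1)\otimes\dots\otimes\CC^2(a_N)$, contradicting Lemma \ref{faithful}. So $D=0$.

\emph{Step 3.}
Both $\ff$ and $CFC^{-1}$ have commutator $[h]_q$ with $\ee$. Their difference has weight $-2$ and commutes with $\ee$. Rescaling the bases of the $L_m$ conjugates $\ee$ to $e$, and an operator of negative weight commuting with $e$ is zero.
\end{proof}

\subsection{The action on solutions and the monodromy}\label{actionsec}
Let $V$ be arbitrary, and identify $\Sol(V_\epsilon)$ with $V$ by evaluation at a base point. Put $(\tau_\mu\psi)(\lambda)=\psi(\lambda+2\pi\ii\mu)$. Using the parameter $\epsilon\hbar$ in place of $\hbar$, define operators on $\Sol(V_\epsilon)$ by
\begin{equation}\label{action}
E_{i,k}=\tau_{\omega_i^\vee}^{\,k}\,\ww_i(\ee_i)\,\tau_{\omega_i^\vee}^{-k},\qquad F_{i,k}=\tau_{\omega_i^\vee}^{-k}\,\ww_i(\ff_i)\,\tau_{\omega_i^\vee}^{\,k},\qquad\cK_i=q_i^{h_i}.
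\end{equation}
They are meromorphic functions of $\epsilon\in\CC$, and they are natural in $V$.

For small $\epsilon$ we have $\tau_\mu\Psi=\Psi e^{2\pi\ii\epsilon A(\mu)}$. Conjugation by this exponential shifts the index $k$ in \eqref{Gamma} by $\pm\alpha_i(\mu)$. So by Lemma \ref{frame} and Proposition \ref{rankone}, the map $v\mapsto\Psi v$ identifies the operators \eqref{Gamma} with the operators \eqref{action}. This is part (3) of the theorem.

By analytic continuation, the operators \eqref{action} satisfy the relations of the quantum loop algebra identically in $\epsilon$, with $q=e^{\pi\ii\epsilon\hbar}$. In the same way
\begin{equation}\label{tau}
\tau_\mu E_{j,k}\tau_\mu^{-1}=E_{j,k+\alpha_j(\mu)},\qquad\tau_\mu F_{j,k}\tau_\mu^{-1}=F_{j,k-\alpha_j(\mu)}.
\end{equation}

We now prove (2) as an identity of meromorphic functions. Put $N_b=q^{-\varrho/2}M_bq^{\varrho/2}$. By \eqref{Mi} and Lemma \ref{ef}(1), $M_{s_i}=\mathbb S_iq_i^{-h_i/2}$ for $i\ge1$. Since $\varrho-s_i\varrho=d_ih_i$, this says that $N_{s_i}=\mathbb S_i$. Next, $N_{t^\mu}=\sigma(t^\mu)\tau_\mu^{-1}$ implements $T_{t^\mu}$, by \eqref{tau} and \eqref{beck}. These elements generate $BW^{ext}$, and $Z(G)$ commutes with all our operators. So conjugation by $N_b$ implements $T_b$ for every $b\in BW^{ext}$.

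There are $i\ge1$ and $b\in BW^{ext}$ such that $bs_ib^{-1}=s_0$ and $T_b$ maps $(\cE_i,\cF_i,\cK_i)$ to $(\cE_0,\cF_0,\cK_0)$. If the node $0$ is joined to a node $i$ by a simple edge, take $b=s_is_0$ \cite{Lu}. Otherwise $\g$ has type $A_1$ or $C_n$, and we take $b\in\Pi$ nontrivial. Then $\sigma(b)$ maps $(e_i,f_i)$ to $(e_0,f_0)$, so it conjugates $\sigma(s_i)$ to $\sigma(s_0)$. Therefore
\begin{equation}\label{zero}
N_{s_0}=N_bN_{s_i}N_b^{-1}=N_b\mathbb S_iN_b^{-1}=\mathbb S_0,\qquad\cE_0^{(r)}=N_b\cE_i^{(r)}N_b^{-1},\qquad\cF_0^{(r)}=N_b\cF_i^{(r)}N_b^{-1}.
\end{equation}

If $\hbar\notin\QQ$, all these operators are holomorphic at $\epsilon=1$, and (1) and (2) are proved.

\subsection{Rational values of $\hbar$}
The operators $N_b^{\pm1}$ are entire in $\epsilon$. By \eqref{zero}, the next proposition shows that Lusztig's form acts on $\Sol(V_\epsilon)$ by entire functions. Setting $\epsilon=1$ then proves (1) and (2) for all $\hbar\neq0$.

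\begin{proposition}\label{entire}
For $i\ge1$ and $r\ge0$, the operators $\ww_i(\ee_i^{(r)})$ and $\ww_i(\ff_i^{(r)})$ on $\Sol(V_\epsilon)$ are entire in $\epsilon$.
\end{proposition}
\begin{proof}
There is no pole at $\epsilon=0$. So let $\hbar$ vary near some $\hbar_0\ne0$, and let $\cO$ be the ring of germs of holomorphic functions at $\hbar_0$. Put $Y_\cO=Y_\hbar\g\otimes_{\CC[\hbar]}\cO$. The family $V_\epsilon$ is a $Y_\cO$-module.

Let $\gamma$ be $\ee_i^{(r)}$ or $\ff_i^{(r)}$. The operator $\ww_i(\gamma)$ acts on the values of solutions at $\lambda$ by $Px^{-\hbar K_i/2}\gamma\,x^{\hbar K_i/2}P^{-1}$. Since $K_i+d_ih_i^2/2$ is central in $U\s_i$, on each weight space this is a power of $x$ times $X=P\gamma P^{-1}$. Take $v=sv_0^{(i)}$ and $y=e^{-s}$, and write $X=\sum_kX_k(x)y^k$. It suffices to show that the Taylor coefficients of the $X_k$ have no pole at $\hbar_0$.

These coefficients are universal. By \eqref{frob}, they are built from $\gamma$, from $Y_\cO$ and from the eigenprojections of $K_i$, with scalars meromorphic in $\hbar$. So they act, compatibly with module maps, on every Yangian module over the fraction field of $\cO$ which is locally finite for $\s_i$. Consider the modules
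$$R_m=Y_\cO\otimes_{U\s_i}L_m,\qquad\bar R_m=R_m/(\hbar-\hbar_0)R_m.$$
Each $R_m$ is free over $\cO$ and locally finite for $\s_i$. Call a universal operator $Z$ \emph{regular} if $Z(1\otimes L_m)\subset R_m$ for all $m$. A regular operator preserves every torsion free, $\s_i$-locally finite $Y_\cO$-module, since such a module is spanned by images of the $1\otimes L_m$. In particular regular operators form an algebra. If $Z$ is not regular, then some $Z(1\otimes w)$ has a pole, with nonzero leading coefficient $\bar Z\in\bar R_m$. We show that all our coefficients are regular.

\emph{Step 1: tensor products in rank one.}
Let $\g=\fsl_2$ and $U=\CC^2(a_1)\otimes\dots\otimes\CC^2(a_N)$. Assume that no nontrivial integer combination of the $a_p$ lies in $\ZZ+\ZZ\hbar_0$. Near $\hbar_0$ there is a holomorphic basis $w_I$, $I\subset\{1,\dots,N\}$, on which $\xi(u)$ acts by $\prod_p(1\pm\hbar/(u-a_p))$, with the sign $+$ for $p\in I$. Distinct eigenvalues of $A$ differ by nontrivial integer combinations of the $a_p$. So the canonical solution exists and is holomorphic at $\hbar_0$. By part (3) and analytic continuation in $\epsilon$, it identifies $\ww(\ee)$ with $E$.

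By \eqref{lweights}, $E_k=\sum_p\zeta_p^kE^{[p]}$, where $\zeta_p=e^{2\pi\ii a_p}$. Here $E^{[p]}$ maps $w_I$ to a multiple of $w_{I\cup\{p\}}$ if $p\notin I$, and to zero otherwise. On $w_{I\cup\{p\}}$ we have
$$\Gamma(1+\hbar)g^+(a_p)=\prod_{p'\ne p}\frac{\Gamma(1+a_p-a_{p'})}{\Gamma(1+a_p-a_{p'}\pm\hbar)},$$
so $E^{[p]}$ is holomorphic at $\hbar_0$. By \eqref{EE}, for distinct $p_1,\dots,p_r$ the operator
$$E^{[p_1]}\cdots E^{[p_r]}\prod_{k<l}\frac{\zeta_{p_k}-\zeta_{p_l}}{q\zeta_{p_k}-q^{-1}\zeta_{p_l}}$$
is symmetric in the $p_k$. It is also holomorphic at $\hbar_0$. The sum of $\prod_{k<l}(q\zeta_{p_k}-q^{-1}\zeta_{p_l})/(\zeta_{p_k}-\zeta_{p_l})$ over all orderings is $[r]_q!$ \cite[III.(1.4)]{Ma}. Hence $E^{(r)}$ is the sum of the displayed operators over all subsets of size $r$, and it has no pole. The same argument, with $g^-$ and $q^{-1}$, applies to $F^{(r)}$. So $X$ has no pole on $U$.

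\emph{Step 2: the coefficients of $X_0$ are regular.}
They involve only $Y^{(i)}$, so we may assume $\g=\fsl_2$. Let $\bar Z\in\bar R_m$ be a leading polar coefficient. By Step 1, it is killed by every map $\bar R_m\to U$ induced by an $\fsl_2$-map $L_m\to(\CC^2)^{\otimes N}$. This holds for generic $a_p$, hence for all $a_p$.

Filter $\bar R_m$ by the degree in the Yangian, and take the top degree part in the $a_p$. The symbol of $\bar Z$ lies in $U(u\fsl_2[u])\otimes L_m$, and it is killed by the analogous maps for $\fsl_2[u]$. Choose
$$U=\CC^2(0)^{\otimes m}\otimes\bigotimes_{p}\big(\CC^2(0)\otimes\CC^2(a_p)\big).$$
Embed $L_m$ as the symmetric power in the first factor, tensored with the invariant vector in each of the other factors. The algebra $u\fsl_2[u]$ kills $\CC^2(0)$. So $Y\otimes w$ is mapped to the tensor product of $w$ with the matrix of $Y$ on $\bigotimes_p\CC^2(a_p)$. By Lemma \ref{faithful} the symbol vanishes, a contradiction.

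\emph{Step 3: induction on $k$.}
Put $A'=A(v_0^{(i)})$. The proof of Lemma \ref{wall} is formal, and it gives $-y\partial_yX=[\Omega(v_0^{(i)}),X]$ universally. We have $\Omega(v_0^{(i)})\in A'+yY_\cO[[x,y]]$. So if the coefficients of $X_0,\dots,X_{k-1}$ are regular, then so are those of $(k+\ad A')X_k$. The element $A'$ commutes with $\s_i$, so right multiplication by $A'$ is an endomorphism of $R_m$. Hence $[A',Z](1\otimes w)=\partial\big(Z(1\otimes w)\big)$, where
$$\partial(Y\otimes w)=[A',Y]\otimes w.$$
It remains to show that $k+\partial$ is injective on $\bar R_m$ for $k\ge1$.

Write $\g=\mathfrak l\oplus\mathfrak m$, where $\mathfrak l=\h+\s_i$ and $\mathfrak m$ is the sum of the other root spaces. By the PBW theorem and symmetrization,
$$\operatorname{gr}\bar R_m=S(\mathfrak m[u])\otimes\big(U\mathfrak l[u]\otimes_{U\s_i}L_m\big).$$
The map $\partial$ raises the filtration by at most one. It induces the derivation $\ad(v_0^{(i)}u)$ of the first factor. Embed $S^p(\mathfrak m[u])$ in $\mathfrak m^{\otimes p}[u_1,\dots,u_p]$. On the summand with roots $\beta_1,\dots,\beta_p$, this derivation is multiplication by $\sum_l\beta_l(v_0^{(i)})u_l$, which is nonzero. So it is injective for $p\ge1$.

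The part $p=0$ lifts to $\ker\partial$, since $A'$ commutes with $Y^{(i)}$ and with all $\xi_{j,r}$. Thus $\partial$ strictly raises the filtration degree on $\bar R_m/\ker\partial$. It follows that $k+\partial$ is injective on this quotient. It is also injective on $\ker\partial$, and the proof is complete.
\end{proof}

\subsection{Comparison with $\GG$}
It remains to prove (4). Let $\hbar\notin\QQ$ and let $V$ be non-congruent. Restrict solutions to the ray $\lambda=s\rho^\vee$, and put $z=e^{-s}$. The canonical solution for $V_\epsilon$ becomes $\sH(z)e^{s\epsilon A(\rho^\vee)}$, where $\sH=\sum\sH_kz^k$ is meromorphic in $\epsilon$. By (3) and analytic continuation, it intertwines $\GG(V_\epsilon)$ and $\Sol(V_\epsilon)$ for generic $\epsilon$. Both actions are holomorphic at $\epsilon=1$. So it suffices to show that $\sH$ has no pole at $\epsilon=1$. Its value there is then a fundamental solution, since $\sH_0=1$.

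Passing to direct summands, we may assume that any two eigenvalues $\chi,\chi'$ of the $\xi_i(u)$ are linked by a chain of steps \eqref{lweights}. Then $\chi'/\chi$ is a product of the factors in \eqref{lweights}, with exponents $n_{j,c}\in\ZZ$, $c\in\Sigma_j$. We claim that the currents $\cK_i(\zeta)$ of $\GG(V)$ have different eigenvalues on $V_\chi$ and $V_{\chi'}$ if $\chi\neq\chi'$.

By \eqref{Gamma}, these eigenvalues are obtained from $\chi,\chi'$ by replacing each linear factor $u-a$ by $\sin\pi(u-a)$. Suppose that they agree. Put $\nu_j=\sum_cn_{j,c}[e^{2\pi\ii c}]$ in the group ring $\ZZ[\CC^\times]$. Comparing divisors gives
$$\sum_j\big([q]^{d_ia_{ij}}-[q]^{-d_ia_{ij}}\big)\nu_j=0\quad\text{for all }i.$$
As $q$ is not a root of unity, the group ring is a free module over the ring of Laurent polynomials in $[q]$. The matrix of this system has nonzero determinant, as its leading term at $[q]=1$ shows. So all $\nu_j$ vanish. Non-congruence then gives $n_{j,c}=0$, that is $\chi=\chi'$.

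Let $p$ be the projection onto $V_\chi$. By the claim, for $\epsilon$ near $1$ it is a Riesz projector of a fixed linear combination of coefficients of the currents on $\GG(V_\epsilon)$. Therefore $Q(z)=\sH p\sH^{-1}$ is the value at $s\rho^\vee$ of the corresponding Riesz projector on $\Sol(V_\epsilon)$. So $Q(z)$ has no pole at $\epsilon=1$ for $0<z<1$. Hence neither do its Taylor coefficients $Q_k$.

We show by induction on $k$ that $\sH_k$ has no pole. From $\sH p=Q\sH p$ and $Q_0=p$ we get
$$(1-p)\sH_kp=(1-p)\sum_{l\ge1}Q_l\sH_{k-l}\,p,$$
which has no pole. By \eqref{frob}, $\big(k+\epsilon\ad A(\rho^\vee)\big)(p\sH_kp)$ has no pole. Since $A(\rho^\vee)$ has a single eigenvalue on $V_\chi$, the operator $k+\epsilon\ad A(\rho^\vee)$ is invertible on $\End V_\chi$. So $p\sH_kp$ has no pole either. Summing over $\chi$ completes the induction, and with it the proof of Theorem \ref{main}. \qed

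\end{document}
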